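\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\rk}{rk}

\title[Amenable groups and topological orbit equivalence]{A minimal action of an amenable group that is not orbit equivalent to a $\Z$-action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated amenable group with a minimal, uniquely ergodic, essentially free action on the Cantor set that is not topologically orbit equivalent to any action of $\Z$.
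Its orbit relation is not even contained in an \'etale equivalence relation.
It follows that the Giordano--Putnam--Skau classification by invariant measures does not extend to minimal actions of amenable groups, which answers a question of Ibarluc\'ia and Melleray.
It also follows that the shift action of an amenable group need not embed continuously in $E_{0}$.

\medskip
\noindent
2020 {\em Mathematics Subject Classification}: 37B05, 37A20, 20M18, 22A22, 43A07.
\end{abstract}

\maketitle

\section{Statement of the theorem}

In ergodic theory, the orbits of an amenable group cannot be told apart from those of a single transformation \cite{OW}.
A topological counterpart of this theory was begun by Giordano, Putnam and Skau \cite{GPS1,GPS2}, who classified the minimal homeomorphisms of the Cantor set up to orbit equivalence by their invariant measures.
Together with Matui, they proved that every minimal Cantor action of a finitely generated abelian group is orbit equivalent to a $\Z$-action \cite{GMPS}.
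This work left open the following problem, which is discussed in \cite[Section~5]{IM}.
\begin{quote}
{\em Is every minimal action of a countable amenable group on the Cantor set orbit equivalent to an action of $\Z$?}
\end{quote}
We shall show that the answer is no.
We first give the definitions needed to state the result, and then describe its relation to earlier work.

By a {\em space} we mean a non-empty compact metrizable zero-dimensional space.
Groups act on spaces by homeomorphisms.
An action is {\em minimal} if all orbits are dense, and {\em uniquely ergodic} if it has exactly one invariant Borel probability measure.
Let $R$ and $E$ be equivalence relations on spaces $X$ and $X'$.
A {\em homomorphism} from $R$ to $E$ is a map $X \rightarrow X'$ taking $R$-related points to $E$-related points.
Two actions are {\em orbit equivalent} if some homeomorphism carries the orbits of the first onto the orbits of the second.

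An equivalence relation on a space $X$ is a groupoid whose identities are the points of $X$.
We call it {\em \'etale} if it admits a second countable topology which makes it an \'etale groupoid and induces the given topology on $X$.
The orbit relation of a free action of a countable group is \'etale, since it may be identified with the transformation groupoid.
Examples are the orbit relation of a minimal homeomorphism of the Cantor set, and the relation $E_{0}$ of eventual agreement on $\{0,1\}^{\N}$.
All AF relations \cite{GPS2} are \'etale as well.

For a countably infinite group $H$, the wreath product $(\Z/2) \wr H = (\bigoplus_{H} \Z/2) \rtimes H$ acts on the Cantor set $\{0,1\}^{H}$:
the direct sum acts by coordinatewise addition and $H$ acts by the shift.
We call this the {\em lamplighter action}.

\begin{maintheorem}
There is a finitely generated infinite amenable group $H$ such that the lamplighter action of the finitely generated amenable group $G = (\Z/2) \wr H$ has the following properties.
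\begin{enumerate}
\item It is minimal and uniquely ergodic, and it is free on a dense $G_{\delta}$ set of full measure.
\item There is no continuous injective homomorphism from its orbit relation to an \'etale equivalence relation.
\end{enumerate}
In particular, it is not orbit equivalent to an action of $\Z$, to an AF relation, or to a free action of any countable group.
\end{maintheorem}

Some points have non-trivial stabilizers, and the proof depends on them.
The narrower version of the problem, in which the action is required to be free at every point, is not settled here.

The closest earlier results are the following.
Hjorth and Molberg \cite{HM} found a minimal Cantor action of a countable group whose orbits are not those of any free action.
Ibarluc\'ia and Melleray \cite[Proposition~5.2]{IM} found actions of $\Z$ and of a free group which are not orbit equivalent although their full groups have the same closure.
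They asked whether this can happen for minimal actions of amenable groups.
In the positive direction, Glasner and Liu \cite{GL} recently proved that every minimal Cantor action of an amenable group has the same invariant measures as some minimal homeomorphism.
Our theorem shows that their conclusion cannot be strengthened to orbit equivalence.

We phrase the proof of Proposition~\ref{duality} in terms of Lawson's non-commutative Stone duality \cite{L}.
This duality replaces a boolean groupoid by the inverse monoid of its compact open bisections, in which meets and relative complements exist.
An unknown \'etale topology thereby becomes a countable algebraic object.
Filtering this monoid by finite subsets assigns a cost to each related pair of points, and the meets ensure that distinct points at bounded cost are uniformly far apart.
We measure the unboundedness of the cost by an ordinal.
We then build a group for which this ordinal can always be decreased.

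Several of the tools are borrowed.
Our ordinal ranks are of the kind studied by Kechris and Louveau \cite{KL}.
The alternation of taking powers with reducing degrees by expanders follows Dinur's gap amplification \cite{D}.
The saving obtained from smoothly varying weights in a high power goes back to Raz \cite{R} and to \cite{KORW}.
The use of a short stationary path between weakly correlated points is modelled on the rotation argument of \cite{KO}.
Finally, placing generators far apart on a cycle is a device of Neumann and Neumann \cite{NN}, and securing amenability one scale at a time is in the spirit of \cite{Er}.

\section{The proof}

We begin by passing from groupoids to inverse monoids and extracting the only structure that we shall use.
Denote the diagonal of $X \times X$ by $\Delta$.
A {\em gauge} on a space $X$ is an increasing sequence $K_{0} \subseteq K_{1} \subseteq \cdots$ of symmetric subsets of $X \times X$, each containing $\Delta$, which satisfies the following two conditions.
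\begin{description}
\item[{\rm (G1)}] $K_{n} \setminus \Delta$ is closed in $X \times X$.
\item[{\rm (G2)}] $K_{n} \circ K_{n} \subseteq K_{n+1}$.
\end{description}
Each $K_{n}$ is then closed, and $\bigcup K_{n}$ is an equivalence relation.
The gauge {\em covers} $R$ if $R \subseteq \bigcup K_{n}$.
We write $|x,y|$ for the least $n$ such that $(x,y) \in K_{n}$.
By (G2),
\begin{equation}\label{chain}
|x_{0},x_{q}| \leq q + \max_{1 \leq i \leq q} |x_{i-1},x_{i}|.
\end{equation}

\begin{proposition}\label{duality}
If there is a continuous injective homomorphism from $R$ to an \'etale equivalence relation, then $R$ is covered by a gauge.
\end{proposition}
\begin{proof}
The inverse image of a gauge under a continuous injection is a gauge.
It is therefore enough to cover an \'etale relation $E$ on a space $X$.
The inclusion of $E$ in $X \times X$ is continuous, so $E$ is hausdorff.
Since $X$ is compact and zero-dimensional, $E$ has a basis of compact open bisections.
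Thus $E$ is a boolean groupoid in the sense of \cite{L}.

By \cite[Proposition~2.18]{L}, its compact open bisections form a boolean inverse monoid $S$, with identity $1 = \Delta$ and with intersection as meet.
By \cite[Lemma~2.2]{L}, the relative complement $s \setminus (s \wedge 1) = s \setminus \Delta$ belongs to $S$ for each $s \in S$, and so it is compact.
Second countability allows us to list $S$ as $s_{0},s_{1},\ldots$.
Put $S_{0} = \{1\}$ and $S_{n+1} = S_{n}S_{n} \cup \{s_{n},s_{n}^{-1}\}$.
These sets are finite, increasing and closed under inversion.
Let $K_{n}$ be the union of the bisections in $S_{n}$.
Then $(K_{n})$ is a gauge with union $E$.
\end{proof}

We next introduce ranks.
Let $f \colon X \rightarrow \N$ be any function on a space.
A {\em height} for $f$ is an ordinal-valued function $\rho$ on $X$ such that each $x \in X$ has a neighbourhood $U$ satisfying the following.
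\begin{description}
\item[{\rm (H1)}] $\rho(y) \leq \rho(x)$ for all $y \in U$.
\item[{\rm (H2)}] $f$ is bounded on $\{y \in U \colon \rho(y) = \rho(x)\}$.
\end{description}
By (H1) and compactness, a height has a largest value.
We write $\rk f < \alpha$ if $f$ has a height all of whose values are less than $\alpha$.
In what follows, $\beta$ is an ordinal and $k$ is a positive integer.

\begin{lemma}\label{heights} \mbox{}
\begin{enumerate}
\item If all the sets $\{x \colon f(x) \leq n\}$ are closed, then $f$ has a height.
\item If $\rk f < 1$, then $f$ is bounded.
\item Suppose that $\rk f < \alpha$, that $\theta \colon X' \rightarrow X$ is continuous, and that $f' \leq f \circ \theta + q$ for a constant $q$.
Then $\rk f' < \alpha$.
\item If $\rk f_{i} < \omega^{\beta}k$ for $1 \leq i \leq q$, then $\rk (\max_{i} f_{i}) < \omega^{\beta}kq$.
When $k = 1$, we even have $\rk (\max_{i} f_{i}) < \omega^{\beta}$.
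\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $X_{0} = X$.
Let $X_{\alpha+1}$ be the set of points of $X_{\alpha}$ at which the restriction of $f$ to $X_{\alpha}$ is not locally bounded, and take intersections at limit ordinals.
These sets are closed.
By Baire's theorem, $X_{\alpha+1} \neq X_{\alpha}$ unless $X_{\alpha}$ is empty.
Thus each $x$ belongs to $X_{\alpha} \setminus X_{\alpha+1}$ for a unique $\alpha$, and $\rho(x) = \alpha$ defines a height.

(2) By (H2), $f$ is locally bounded, and $X$ is compact.

(3) If $\rho$ is a height for $f$, then $\rho \circ \theta$ is a height for $f'$.

(4) Recall that the natural sum $\oplus$ of ordinals adds the coefficients of their Cantor normal forms, and that it is strictly increasing in each argument.
Let $\rho_{i} < \omega^{\beta}k$ be a height for $f_{i}$, and put $\rho = \rho_{1} \oplus \cdots \oplus \rho_{q}$.
For $y$ near $x$ we have $\rho_{i}(y) \leq \rho_{i}(x)$ for all $i$.
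Hence $\rho(y) \leq \rho(x)$, with equality only if $\rho_{i}(y) = \rho_{i}(x)$ for all $i$.
So $\rho$ is a height for $\max_{i} f_{i}$.
Its values are less than $\omega^{\beta}(q(k-1)+1)$.
\end{proof}

Let $\F$ be the free group on $a$ and $b$, and let $Y$ be a space on which $\F$ acts.
Given a gauge covering the orbit relation, put $f_{w}(y) = |y,wy|$ for $w \in \F$.
Each $f_{w}$ has a height by Lemma~\ref{heights}(1).
We write $\rk Y < \alpha$ if there is such a gauge for which $\rk f_{a} < \alpha$ and $\rk f_{b} < \alpha$.
This property is inherited by every $\F$-space that embeds equivariantly in $Y$.
If a gauge witnesses $\rk Y < \omega^{\beta}k$, then \eqref{chain} and Lemma~\ref{heights} give, for $q \geq 1$,
\begin{equation}\label{words}
\rk f_{w} < \omega^{\beta}kq \quad \text{whenever $w$ has length at most $q$.}
\end{equation}

We now construct the finite graph that will be used to decrease ranks.
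We need the existence of expanders in the following form.
There are an integer $r \geq 1$ and a number $\delta > 0$ such that every finite set $B$ has permutations $\pi_{1},\ldots,\pi_{r}$ satisfying
\begin{equation}\label{expander}
\#\{(x,i) \colon x \in U,\ \pi_{i}x \notin U\} \geq \delta \,\# U \quad \text{whenever $U \subseteq B$ and $\# U \leq \tfrac12 \# B$.}
\end{equation}
For large $B$, random permutations will do \cite[Section~1.2]{Lu}.
For the finitely many remaining sizes, use a cyclic permutation and decrease $\delta$.
We fix $r$ and $\delta$ once and for all.

Let $L$ be a positive even integer, and put
$$m = L^{2}, \qquad V = \{a,b\} \times \{1,\ldots,2L\}, \qquad \Xi = \F \times V.$$
One should picture $(g,s,i)$ as the $i$th of $2L$ points along the edge from $g$ to $sg$ in the Cayley tree.
We define two partitions of $\Xi$.
The blocks of $\cA$ are the pairs $\{(g,s,2i-1),(g,s,2i)\}$.
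The blocks of $\cB$ are the pairs $\{(g,s,2i),(g,s,2i+1)\}$ with $1 \leq i < L$, together with the junctions
$$J_{g} = \{(g,a,1),\ (g,b,1),\ (a^{-1}g,a,2L),\ (b^{-1}g,b,2L)\}.$$
An {\em $\cA$-box} in $\Xi^{m}$ is a product of $m$ blocks of $\cA$, and {\em $\cB$-boxes} are defined likewise.

The group $\F$ acts on the right of $\Xi$ by $(g,v)h = (gh,v)$, preserving both partitions.
Each block projects injectively to $V$, so $\F^{m}$ permutes the boxes of either kind freely.
Choose permutations satisfying \eqref{expander} on one box in each orbit, and translate them to the other boxes.
We obtain permutations $\pi_{1},\ldots,\pi_{2r}$ of $\Xi^{m}$ which commute with $\F^{m}$.
The first $r$ preserve every $\cA$-box and satisfy \eqref{expander} there, and the last $r$ do the same for $\cB$-boxes.
By \eqref{expander}, each box lies in a single orbit of the group they generate.
Since the coordinates can be moved through overlapping blocks one at a time, this group is transitive on $\Xi^{m}$.

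Let $\Sigma \subseteq \Xi$ consist of the $8L$ points $(1,s,i)$ and $(s^{-1},s,i)$.
It is a star with four legs meeting at $J_{1}$.
The distance from a point to the tip of its leg is
$$d(1,s,i) = 2L-i, \qquad d(s^{-1},s,i) = i-1.$$
Define a probability measure $\nu$ on $\Xi$, vanishing outside $\Sigma$, by $\nu(x) = d(x)^{2}/Z$.
Here $Z = 4\sum_{u<2L} u^{2}$, so that $4L^{3} \leq Z \leq 11L^{3}$ and $\nu(x) \leq 1/L$.
The tips have measure zero, and so every block meeting the support of $\nu$ lies in $\Sigma$.
If $x = (s^{-1},s,i)$ with $L/2 < i \leq 3L/2$, then $d(x)$ and $d(xs)$ are both at least $L/2$.
Hence
\begin{equation}\label{overlap}
\sum_{x \in \Xi} \min\{\nu(x),\nu(xs)\} \geq \frac{1}{44} \qquad (s = a,b).
\end{equation}

\begin{lemma}\label{walk}
There are random points $x_{0},\ldots,x_{16L}$ of $\Sigma$ with the following properties.
\begin{enumerate}
\item Each $x_{n}$ has law $\nu$.
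\item The points $x_{n-1}$ and $x_{n}$ lie in a common block of $\cA$ when $n$ is odd, and in a common block of $\cB$ when $n$ is even.
\item $\Pr(x_{0} = x,\ x_{16L} = x') \geq \frac18 \nu(x)\nu(x')$ for all $x,x' \in \Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $1 \leq u < 2L$, let $\Sigma_{u} = \{x \in \Sigma \colon d(x) \geq u\}$ and $n_{u} = \#\Sigma_{u} \leq 8L$.
List the points of $\Sigma_{u}$ on one leg as $p_{1},\ldots,p_{q}$, starting at the junction, and form the sequence $p_{1},\ldots,p_{q},p_{q},\ldots,p_{1}$.
Concatenate these sequences over the four legs.
We get a cyclic sequence $(z_{j})$, indexed by $\Z/2n_{u}$ and beginning with $z_{0}$, in which every point of $\Sigma_{u}$ occurs twice.
The points $z_{2j},z_{2j+1}$ share a block of $\cA$, and the points $z_{2j+1},z_{2j+2}$ share a block of $\cB$.
Let $\sigma$ be the involution of $\Z/2n_{u}$ exchanging each $2j$ with $2j+1$, and let $\tau$ be the one exchanging each $2j+1$ with $2j+2$.

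Choose $u$ with probability $(2u-1)n_{u}/Z$.
These numbers sum to $1$ because $d(x)^{2} = \sum_{u \leq d(x)} (2u-1)$.
Given $u$, choose $j_{0} \in \Z/2n_{u}$ and $T \in \{0,\ldots,2n_{u}-1\}$ uniformly and independently.
Obtain $j_{1},j_{2},\ldots$ by applying $\sigma,\tau,\sigma,\ldots$ in turn for $T$ steps and standing still afterwards.
Put $x_{n} = z_{j_{n}}$.
Then (2) holds.

Given $u$ and $T$, the index $j_{n}$ is the image of $j_{0}$ under a permutation.
So $x_{n}$ is uniform on $\Sigma_{u}$, and averaging over $u$ gives (1).
The final index is $j_{0}+T$ if $j_{0}$ is even, and $j_{0}-T$ if $j_{0}$ is odd.
Thus $x_{0}$ and $x_{16L}$ are independent given $u$, and the probability in (3) equals
$$\sum_{u \leq \min\{d(x),d(x')\}} \frac{2u-1}{Zn_{u}} \geq \frac{\min\{\nu(x),\nu(x')\}}{8L} \geq \frac{\nu(x)\nu(x')}{8}.$$
This proves (3).
\end{proof}

Our graph has vertex set $\Sigma^{m}$, which carries the product measure $\nu^{m}$.
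Its edge set $\cE$ consists of the pairs $(\xi,i)$ such that $\xi$ and $\pi_{i}\xi$ both belong to $\Sigma^{m}$, and the edge $(\xi,i)$ joins these two vertices.
Let $\nu_{\cA}$ and $\nu_{\cB}$ be obtained by averaging $\nu$ over the blocks of $\cA$ and $\cB$ respectively.
Put
$$\mu(\xi,i) = \frac{\nu_{\cA}^{m}(\xi)}{2r} \quad (i \leq r), \qquad \mu(\xi,i) = \frac{\nu_{\cB}^{m}(\xi)}{2r} \quad (i > r).$$
Boxes of positive measure lie in $\Sigma^{m}$, so $\mu$ is a probability measure on $\cE$.
What matters in the next result is that $L^{-3/2}$ is much larger than $1/m$.

\begin{proposition}\label{giant}
There is a constant $c > 0$, independent of $L$, with the following property.
If $D \subseteq \cE$ and $\mu(D) \leq cL^{-3/2}$, then the graph $(\Sigma^{m},\cE \setminus D)$ has a connected component of $\nu^{m}$-measure at least $0.99$.
\end{proposition}
\begin{proof}
Let $B \subseteq \Sigma^{m}$ be an $\cA$-box.
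Consider the graph on $B$ formed by the edges $(\xi,i) \notin D$ with $\xi \in B$ and $i \leq r$.
Call a point of $B$ {\em stray} if its component in this graph contains at most half of $B$.
Any two points of $B$ that are not stray lie in the same component.
Applying \eqref{expander} to each small component, we see that the number of stray points in $B$ is at most $\delta^{-1}\#\{(\xi,i) \in D \colon \xi \in B,\ i \leq r\}$.
The measure $\nu_{\cA}^{m}$ is constant on $B$.
So the set $W_{\cA}$ of stray points in all these boxes satisfies
$$\nu_{\cA}^{m}(W_{\cA}) \leq 2r\mu(D)/\delta.$$

We convert this into a bound for $\nu^{m}(W_{\cA})$.
Consider the sum of $\nu(x)^{3}/\nu_{\cA}(x)^{2}$ over the support of $\nu_{\cA}$.
A two-point block in this support has masses $p = (u+1)^{2}/Z$ and $q = u^{2}/Z$ for some $u$, and it contributes
$$\frac{4(p^{3}+q^{3})}{(p+q)^{2}} = p+q+\frac{3(p-q)^{2}}{p+q} \leq p+q+\frac{6}{Z}.$$
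There are at most $4L$ such blocks, so the sum is at most $1+6/L^{2}$.
As $m = L^{2}$, the corresponding sum for the product measures is at most $\exp(6) < 8^{3}$.
H\"older's inequality now gives
$$\nu^{m}(W_{\cA}) \leq 8\,\nu_{\cA}^{m}(W_{\cA})^{2/3} \leq 8(2rc/\delta)^{2/3}L^{-1}.$$
Define $W_{\cB}$ in the same way.
It satisfies the same bound, because $\nu$ is constant on $J_{1}$ and this block contributes only its mass to the sum.

Take $m$ independent copies of the sequence in Lemma~\ref{walk}.
They form a random sequence $\xi_{0},\ldots,\xi_{16L}$ in $\Sigma^{m}$, each term of which has law $\nu^{m}$.
Consecutive terms share a box contained in $\Sigma^{m}$.
If no term belongs to $W_{\cA} \cup W_{\cB}$, then all the terms lie in one component of $(\Sigma^{m},\cE \setminus D)$.
Hence
\begin{equation}\label{apart}
\Pr(\text{$\xi_{0}$ and $\xi_{16L}$ lie in different components}) \leq 272(2rc/\delta)^{2/3}.
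\end{equation}

Let $Q$ be the Markov operator on $L^{2}(\nu)$ describing the passage from $x_{0}$ to $x_{16L}$.
By Lemma~\ref{walk}, $Q = \frac18 \Pi + \frac78 Q'$, where $\Pi$ is the projection onto the constants and $Q'$ is a Markov operator preserving $\nu$.
Thus $Q$ fixes the constants, preserves their orthogonal complement, and has norm at most $\frac78$ on that complement.
The same is then true of $Q^{\otimes m}$.
For $C \subseteq \Sigma^{m}$ it follows that
$$\Pr(\xi_{0} \in C,\ \xi_{16L} \in C) \leq \tfrac78 \nu^{m}(C) + \tfrac18 \nu^{m}(C)^{2}.$$
Let $\gamma$ be the largest measure of a component.
Summing over the components shows that the probability in \eqref{apart} is at least $(1-\gamma)/8$.
Therefore $\gamma \geq 0.99$ when $c$ is small enough in terms of $r$ and $\delta$.
\end{proof}

We fix this constant $c$, and use the permutations $\pi_{i}$ to build new actions from old ones.
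Identify $\Xi^{m}$ with $\F^{m} \times V^{m}$.
Since $\pi_{i}$ commutes with the right action, it has the form
$$\pi_{i}(\mathbf{g},\mathbf{v}) = (\mathbf{w}_{i}(\mathbf{v})\mathbf{g},\ \bar{\pi}_{i}\mathbf{v}),$$
where $\mathbf{w}_{i}(\mathbf{v}) \in \F^{m}$ and $\bar{\pi}_{i}$ is a permutation of $V^{m}$.
For any $\F$-space $Y$, the same formula defines a homeomorphism $\pi_{i}$ of $Y^{m} \times V^{m}$.
For $\xi = (\mathbf{g},\mathbf{v}) \in \Xi^{m}$ and $\by \in Y^{m}$, put $\xi \cdot \by = (\mathbf{g}\by,\mathbf{v})$.
The map $\by \mapsto \xi \cdot \by$ is a continuous injection, and
\begin{equation}\label{equivariance}
\pi_{i}(\xi \cdot \by) = (\pi_{i}\xi) \cdot \by, \qquad (\xi\mathbf{h}) \cdot \by = \xi \cdot (\mathbf{h}\by) \quad (\mathbf{h} \in \F^{m}).
\end{equation}

Let $t$ be a positive integer.
Define
$$\T(Y) = \T_{L,t}(Y) = Y^{m} \times V^{m} \times \Z/2rt,$$
and call the fibres over the last coordinate {\em sheets}.
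Let $a$ act by adding $1$ to the last coordinate.
Let $b$ act as $\pi_{i}$ on sheet $it$, for $1 \leq i \leq 2r$, and as the identity on all other sheets.
This makes $\T(Y)$ an $\F$-space.
We identify $Y^{m} \times V^{m}$ with sheet $0$.
On this sheet $\pi_{i}$ is implemented by the word $a^{-it}ba^{it}$, which has length at most
$$\ell = 4rt+1.$$

\begin{lemma}\label{crude}
There is a positive integer $\lambda$, depending only on the construction $\T$, such that $\rk \T(Y) < \omega^{\beta}k$ implies $\rk Y < \omega^{\beta}k\lambda$.
\end{lemma}
\begin{proof}
Fix $\xi \in \Xi^{m}$ and put $\iota(y) = \xi \cdot (y,\ldots,y)$.
Let $s \in \{a,b\}$.
By transitivity, some product of the $\pi_{i}^{\pm 1}$ takes $\xi$ to $\xi(s,\ldots,s)$.
By \eqref{equivariance}, there is therefore a word $w_{s} \in \F$, independent of $Y$, such that $w_{s}\iota(y) = \iota(sy)$ for all $y$.
Let $\lambda$ bound the lengths of $w_{a}$ and $w_{b}$.
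Pull the gauge back along $\iota$ and apply \eqref{words}.
\end{proof}

Call an $\F$-space $Y$ {\em shrinkable} if it has a fixed point $o$ such that every neighbourhood of $o$ contains the image of an equivariant continuous injection $Y \rightarrow Y$.
For these spaces Lemma~\ref{crude} can be greatly improved.
This is the main step of the proof.

\begin{proposition}\label{drop}
Let $Y$ be shrinkable, and suppose that $k\ell \leq cL^{1/2}$.
If $\rk \T(Y) < \omega^{\beta}k$, then $\rk Y < \omega^{\beta}$.
\end{proposition}
\begin{proof}
Let $(K_{n})$ be a gauge on $\T(Y)$ witnessing the hypothesis.
For an edge $e = (\xi,i) \in \cE$, define $\varphi_{e} \colon Y^{m} \rightarrow \N$ by
$$\varphi_{e}(\by) = |\xi \cdot \by,\ (\pi_{i}\xi) \cdot \by|.$$
By \eqref{words} and \eqref{equivariance}, it has a height $\rho_{e} < \omega^{\beta}k\ell$.
Write $\rho_{e} = \omega^{\beta}\kappa_{e} + \rho'_{e}$, where $\kappa_{e}$ takes integer values less than $k\ell$ and $\rho'_{e} < \omega^{\beta}$.
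The function $\kappa_{e}$ also satisfies (H1).

We first find a copy of $Y$ along which most of the $\kappa_{e}$ keep a fixed value.
The function $\Psi = \sum_{e} \mu(e)\kappa_{e}$ takes finitely many values, all in $[0,k\ell]$.
For $0 \leq j \leq m$, let $p_{j}$ be its minimum on $Y^{j} \times \{o\}^{m-j}$.
Since $p_{0}-p_{m} \leq k\ell$, we may fix $j \geq 1$ such that
$$p_{j-1}-p_{j} \leq k\ell/m \leq cL^{-3/2}.$$
Choose $\bz \in Y^{j-1} \times \{o\}^{m-j+1}$ with $\Psi(\bz) = p_{j-1}$.
Given an equivariant continuous injection $\theta \colon Y \rightarrow Y$, let $\bz_{y}$ be obtained from $\bz$ by replacing its $j$th coordinate, which is $o$, by $\theta(y)$.
As $\cE$ is finite and $Y$ is shrinkable, we can choose $\theta$ so that
$$\kappa_{e}(\bz_{y}) \leq \kappa_{e}(\bz) \quad \text{for all $e \in \cE$ and $y \in Y$.}$$
Let $D(y)$ be the set of edges for which this inequality is strict.
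Then
$$\mu(D(y)) \leq \Psi(\bz)-\Psi(\bz_{y}) \leq p_{j-1}-p_{j} \leq cL^{-3/2}.$$
By Proposition~\ref{giant}, the graph $(\Sigma^{m},\cE \setminus D(y))$ has a component $C(y)$ of measure at least $0.99$.

Next we bound the rank of the costs on the edges that remain.
The set $Y_{e} = \{y \colon e \notin D(y)\}$ is closed by (H1).
Put $\Phi_{e}(y) = \varphi_{e}(\bz_{y})$ on $Y_{e}$, and $\Phi_{e}(y) = 0$ elsewhere.
Since $\kappa_{e}(\bz_{y})$ is constant on $Y_{e}$, the function equal to $\rho'_{e}(\bz_{y})$ on $Y_{e}$ and to $0$ elsewhere is a height for $\Phi_{e}$.
By Lemma~\ref{heights}(4), the function $\Phi = \max_{e} \Phi_{e}$ satisfies $\rk \Phi < \omega^{\beta}$.
Put $q = \#\Sigma^{m}$.
Following a path in $C(y)$ and using \eqref{chain}, we get
\begin{equation}\label{inside}
|\xi \cdot \bz_{y},\ \xi' \cdot \bz_{y}| \leq \Phi(y)+q \qquad (\xi,\xi' \in C(y)).
\end{equation}

We now define a gauge on $Y$.
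Call $A \subseteq \Sigma^{m}$ a {\em majority} if $\nu^{m}(A) > \frac12$.
Let $K'_{n}$ consist of the diagonal together with the pairs $(y,y')$ for which there are majorities $A,A'$ such that
\begin{equation}\label{majority}
(\xi \cdot \bz_{y},\ \xi' \cdot \bz_{y'}) \in K_{n} \quad \text{for all $\xi \in A$ and $\xi' \in A'$.}
\end{equation}
These sets are symmetric and increasing.
They satisfy (G2), because the two majorities used at a middle point have a common element.
To check (G1), fix $A$ and $A'$ and choose $\zeta \in A \cap A'$.
A pair satisfying the closed condition \eqref{majority} lies off the diagonal precisely when $(\zeta \cdot \bz_{y},\ \zeta \cdot \bz_{y'}) \in K_{n} \setminus \Delta$.
This is again a closed condition.
There are finitely many choices of $A$ and $A'$, so $K'_{n} \setminus \Delta$ is closed.

It remains to estimate the cost of a generator $s \in \{a,b\}$ in this gauge.
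Let $\mathbf{s} \in \F^{m}$ have $s$ in position $j$ and $1$ elsewhere, so that $\bz_{sy} = \mathbf{s}\bz_{y}$.
By \eqref{overlap},
$$\sum_{\xi \in \Xi^{m}} \min\{\nu^{m}(\xi),\nu^{m}(\xi\mathbf{s})\} \geq \frac{1}{44} > 0.02.$$
The terms with $\xi \notin C(sy)$ contribute at most $0.01$, and so do those with $\xi\mathbf{s} \notin C(y)$.
Hence there is $\xi \in C(sy)$ with $\xi\mathbf{s} \in C(y)$.
By \eqref{equivariance}, $\xi \cdot \bz_{sy} = (\xi\mathbf{s}) \cdot \bz_{y}$.
Pass through this common point and apply \eqref{inside} on either side.
The majorities $C(y)$ and $C(sy)$ then show that
$$(y,sy) \in K'_{n} \quad \text{for } n = \max\{\Phi(y),\Phi(sy)\}+q+1.$$
Thus $(K'_{n})$ covers the orbit relation of $Y$.
By parts (3) and (4) of Lemma~\ref{heights}, it witnesses $\rk Y < \omega^{\beta}$.
\end{proof}

We want to iterate $\T$ infinitely often without losing amenability.
Put $\Omega = V^{m} \times \Z/2rt$, a finite set.
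The formulas for $a$ and $b$ on $\T(Y) = Y^{m} \times \Omega$ define a homomorphism
$$\psi \colon \F \rightarrow (\F^{m})^{\Omega} \rtimes \mathrm{Sym}(\Omega),$$
independent of $Y$, through which $\F$ acts.
For a normal subgroup $N$ of $\F$, define the normal subgroup
$$\T^{\sharp}(N) = \psi^{-1}\big((N^{m})^{\Omega}\big).$$
Let $M_{t}$ be the normal closure of the commutators $[b,a^{n}ba^{-n}]$ with $0 < n < t$.

\begin{lemma}\label{kernels} \mbox{}
\begin{enumerate}
\item If $N$ acts trivially on $Y$, then $\T^{\sharp}(N)$ acts trivially on $\T(Y)$.
\item $\T^{\sharp}$ preserves inclusions, intersections, and unions of increasing sequences.
\item If $\F/N$ is amenable, then so is $\F/\T^{\sharp}(N)$.
\item $\T^{\sharp}(N)$ contains $M_{t}$ and does not contain $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) follow from the definition, since $m$ and $\Omega$ are finite.

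(3) The group $\F/\T^{\sharp}(N)$ embeds in a finite extension of a finite power of $\F/N$.

(4) For $0 < n < t$, the elements $\psi(b)$ and $\psi(a^{n}ba^{-n})$ are supported on disjoint sets of sheets, and so they commute.
The element $a$ permutes $\Omega$ non-trivially.
\end{proof}

\begin{proposition}\label{groups}
There are constructions $\T_{j} = \T_{L_{j},t_{j}}$, with associated constants $\ell_{j}$ and $\lambda_{j}$, and normal subgroups $N_{j}$ of $\F$, for $j \geq 1$, such that the following hold.
\begin{enumerate}
\item $N_{j} = \T_{j}^{\sharp}(N_{j+1})$.
\item $j\lambda_{1} \cdots \lambda_{j-1}\ell_{j} \leq cL_{j}^{1/2}$.
\item $\F/N_{1}$ is amenable.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a normal subgroup $N$ {\em $\varepsilon$-good} if there is a finitely supported probability measure $p$ on $\F/N$ with $\|sp-p\|_{1} < \varepsilon$ for $s = a,b$.
By Reiter's criterion, $\F/N$ is amenable if and only if $N$ is $\varepsilon$-good for every $\varepsilon > 0$.
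A normal subgroup containing an $\varepsilon$-good one is $\varepsilon$-good.
If the union of an increasing sequence of normal subgroups is $\varepsilon$-good, then so is one of its terms.
Indeed, after lifting $p$ to a finitely supported measure on $\F$, the two inequalities depend on only finitely many equalities in the quotient.

Put $M = \bigcup_{t} M_{t}$.
The normal closure of $b$ in $\F/M$ is abelian, so $\F/M$ is metabelian and hence amenable.

Suppose that $\T_{1},\ldots,\T_{j-1}$ have been chosen.
Put $\Theta_{j} = \T_{1}^{\sharp} \circ \cdots \circ \T_{j-1}^{\sharp}$, with $\Theta_{1}$ the identity.
By Lemma~\ref{kernels}, $\F/\Theta_{j}(M)$ is amenable and $\Theta_{j}(M) = \bigcup_{t} \Theta_{j}(M_{t})$.
Choose $t_{j}$ so that $\Theta_{j}(M_{t_{j}})$ is $1/j$-good.
This determines $\ell_{j} = 4rt_{j}+1$.
Now choose an even $L_{j}$ large enough for (2).
This gives $\T_{j}$ and $\lambda_{j}$, and completes the recursive step.

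Define
$$N_{j} = \bigcap_{n \geq j} \T_{j}^{\sharp} \circ \cdots \circ \T_{n}^{\sharp}(\F).$$
The intersection is decreasing, and (1) follows from Lemma~\ref{kernels}(2).
By Lemma~\ref{kernels}(4), $N_{j}$ contains $M_{t_{j}}$.
Hence $N_{1} = \Theta_{j}(N_{j})$ contains $\Theta_{j}(M_{t_{j}})$.
So $N_{1}$ is $1/j$-good for every $j$, which proves (3).
\end{proof}

Put $\Gamma_{j} = \F/N_{j}$.
Let $Y_{j}$ be the space of all maps $y \colon \Gamma_{j} \rightarrow \{0,1\}^{\N}$, with the product topology and the action $(gy)(h) = y(hg)$.
We regard it as an $\F$-space.

The space $Y_{j}$ is shrinkable.
Take $o$ to be identically zero, and map $Y_{j}$ into a given neighbourhood of $o$ by prefixing a long string of zeros to every $y(h)$.
Moreover, every $\Gamma_{j}$-space $Y$ embeds equivariantly in $Y_{j}$:
choose a topological embedding $\iota \colon Y \rightarrow \{0,1\}^{\N}$, and send $y$ to the map $h \mapsto \iota(hy)$.
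By Lemma~\ref{kernels}(1), this applies to $\T_{j}(Y_{j+1})$.
Therefore
\begin{equation}\label{inherit}
\rk Y_{j} < \alpha \quad \text{implies} \quad \rk \T_{j}(Y_{j+1}) < \alpha.
\end{equation}

\begin{proposition}\label{nogauge}
No gauge covers the orbit relation of $Y_{1}$.
\end{proposition}
\begin{proof}
Suppose that one does.
By Lemma~\ref{heights}(1), we have $\rk Y_{1} < \alpha$ for some ordinal $\alpha$.
So there is a least ordinal $\beta$ such that $\rk Y_{j} < \omega^{\beta}k$ for some $j$ and $k$.
Fix such $j$ and $k$, and put $n = \max\{j,k\}$.
Repeated use of \eqref{inherit} and Lemma~\ref{crude} gives
$$\rk \T_{n}(Y_{n+1}) < \omega^{\beta}k', \quad \text{where } k' = k\lambda_{j} \cdots \lambda_{n-1}.$$
By Proposition~\ref{groups}(2), we have $k'\ell_{n} \leq cL_{n}^{1/2}$.
Proposition~\ref{drop} therefore yields $\rk Y_{n+1} < \omega^{\beta}$.

Suppose that $\beta > 0$.
Heights have largest values, and every ordinal below $\omega^{\beta}$ is below $\omega^{\beta'}k''$ for some $\beta' < \beta$ and some integer $k''$.
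This contradicts the choice of $\beta$.

Suppose that $\beta = 0$.
Then $f_{a}$ is bounded, by Lemma~\ref{heights}(2).
So all the pairs $(y,ay)$ with $y \in Y_{n+1}$ and $ay \neq y$ lie in a single closed set $K_{i} \setminus \Delta$.
Such pairs exist because $a \notin N_{n+1}$.
Since $Y_{n+1}$ is shrinkable, they accumulate at $(o,o) \in \Delta$.
This is again a contradiction.
\end{proof}

\begin{proof}[Proof of the theorem]
Put $H = \Gamma_{1} \times \Z$ and $X = \{0,1\}^{H}$.
By Proposition~\ref{groups}, the groups $H$ and $G = (\Z/2) \wr H$ are amenable.
They are generated by three and four elements respectively.

(1) The subgroup $\bigoplus_{H} \Z/2$ is transitive on the cylinders over each finite set of coordinates.
It therefore acts minimally, and the only probability measure it preserves is the fair coin measure.
The shift preserves this measure too.
A non-trivial element of $\bigoplus_{H} \Z/2$ has no fixed points.
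If $g \in G$ has image $h \neq 1$ in $H$, then there is a finite subset of $H$ outside which every fixed point $x$ of $g$ satisfies $x(u) = x(uh)$.
Infinitely many of the pairs $\{u,uh\}$ can be chosen disjoint, so the fixed set of $g$ is null.
It is also closed, and hence nowhere dense.
Since $G$ is countable, (1) follows.

(2) As a $\Gamma_{1}$-space, $X = (\{0,1\}^{\Z})^{\Gamma_{1}}$ is isomorphic to $Y_{1}$.
A gauge covering the orbit relation of $G$ would cover that of $\Gamma_{1}$, contrary to Proposition~\ref{nogauge}.
Now apply Proposition~\ref{duality}.

For the last assertion, note that a $\Z$-action orbit equivalent to ours would be minimal on an infinite space, and so would be free.
All the relations listed are therefore \'etale.
\end{proof}

\begin{remark}
The transformation groupoid $G \ltimes X$ is itself a boolean groupoid, and its dual monoid acts on $X$ with the same orbits as $G$.
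This does not conflict with the theorem.
In that monoid the meet $s \wedge 1$ corresponds only to the interior of the fixed set of $s$, whereas Proposition~\ref{duality} needs it to be the whole fixed set.
What we have proved is that no other countable inverse monoid of homeomorphisms between clopen sets can cover these orbits and be closed under intersections of graphs.
\end{remark}

\section{Odometers and tail equivalence}

We now compare our example with the simplest minimal homeomorphism.
Enumerate $H$, so that $X$ becomes $\{0,1\}^{\N}$, and let $\Z$ act on $X$ by the dyadic odometer, that is, by addition of $1$ with carry.
The {\em full group} of an action is the group of all homeomorphisms that keep each point in its orbit.
We give the homeomorphism group of $X$ the topology of uniform convergence.

Two minimal homeomorphisms with the same invariant measures are orbit equivalent \cite[Theorem~2.2]{GPS1}, and hence so are two whose full groups have the same closure.
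The question in \cite[Section~5]{IM} is whether the second statement holds for minimal actions of countable amenable groups.
Both statements fail in that generality.

\begin{proposition}
The lamplighter action of $G$ and the dyadic odometer have the same unique invariant probability measure, and their full groups have the same closure.
They are not orbit equivalent.
\end{proposition}
\begin{proof}
In both cases the invariant measure is the fair coin measure.
Let $\mathcal{H}$ be the closed group of homeomorphisms preserving it.
An element of either full group agrees with elements of the acting group on the pieces of a countable Borel partition, so it belongs to $\mathcal{H}$.

Let $P$ be the group of homeomorphisms which, for some $n$, permute the prefixes of length $n$ and leave the remaining coordinates unchanged.
Both orbit relations contain $E_{0}$, so both full groups contain $P$.
It is enough to show that $P$ is dense in $\mathcal{H}$.
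Let $\phi \in \mathcal{H}$, and let $U_{1},\ldots,U_{q}$ be a clopen partition of $X$.
For large $n$, the sets $U_{i}$ and $\phi^{-1}(U_{i})$ are unions of cylinders of length $n$.
They contain equally many such cylinders, because they have equal measure.
Hence some $p \in P$ satisfies $p^{-1}(U_{i}) = \phi^{-1}(U_{i})$ for all $i$, which proves density.

The last assertion is part of the theorem.
\end{proof}

Our final observation concerns Weiss's question of whether Borel actions of countable amenable groups are hyperfinite; see \cite{CJMST} for an account.
Equivalently, the question asks for Borel embeddings of their orbit relations in $E_{0}$.
For the shift actions of $\Z$ and of $\Z^{d}$ the embedding can be chosen continuous \cite{BJ,GJ}.
This stronger conclusion does not hold for all amenable groups.

\begin{proposition}
For the finitely generated amenable group $H$, there is no continuous injective homomorphism from the orbit relation of the shift on $\{0,1\}^{H}$ to $E_{0}$.
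\end{proposition}
\begin{proof}
The relation $E_{0}$ is \'etale, and the orbit relation of $H$ contains that of $\Gamma_{1}$.
Apply Propositions~\ref{duality} and~\ref{nogauge}.
\end{proof}

Our ranks depend on the sets $K_{n}$ being closed, so the argument says nothing about Borel embeddings.
For free actions, the missing ingredient is a substitute for the fixed point $o$ in Proposition~\ref{drop}, which is what allowed us to control the functions $\kappa_{e}$ along a whole copy of $Y$ at once.

\end{document}
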